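\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\B}{{\mathbb B}}
\newcommand{\E}{{\bf E}}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\la}{\lambda}
\newcommand{\cG}{{\cal G}}
\newcommand{\cK}{{\cal K}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cP}{{\cal P}}
\newcommand{\cR}{{\cal R}}
\newcommand{\cT}{{\cal T}}
\newcommand{\cU}{{\cal U}}
\newcommand{\cV}{{\cal V}}
\newcommand{\cX}{{\cal X}}
\newcommand{\cY}{{\cal Y}}
\newcommand{\cZ}{{\cal Z}}
\newcommand{\supp}{\mathop{\rm supp}\nolimits}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

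\begin{document}
\title{Equipartition in the inviscid limit for generic weakly nonlinear systems.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Hamiltonian systems with $n\ge3$ degrees of freedom, damped at a rate $\nu$ and driven by a white noise of size $\sqrt\nu$. We prove that for a $C^\infty$-generic Hamiltonian $H$ every first integral $F$ of the Sobolev class $W^{1,2}$ satisfies $dF\wedge dH=0$ almost everywhere on the union of the KAM tori. This determines the inviscid limit for generic weakly nonlinear systems. If first $\nu$ and then the nonlinearity tend to zero, the stationary measures converge to a Gibbs measure with a single, explicit temperature, whatever the distribution of the damping and of the noise among the modes. So equipartition holds although KAM tori fill almost all of the phase space. For the damped/driven Schr\"odinger equation with a generic small smoothing Hamiltonian nonlinearity we obtain a complete energy cascade along a sequence of viscosities.
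\end{abstract}

\tableofcontents

\section{Introduction}
In \cite{K13} Kuksin found the small viscosity limit for a non-resonant linear Schr\"odinger equation, perturbed by a damping, a noise and a nonlinearity which all act on the time scale $\nu^{-1}$. The limit is governed by effective equations, and the Hamiltonian part of the nonlinearity does not enter them. If the damping is linear, the stationary measures converge to a Gaussian measure in which each mode keeps its own temperature. With the 2d Euler equation in mind, he asked whether such a description, known for linear and integrable systems, has any bearing on non-integrable ones, and how the inviscid limit is selected among the invariant measures.

In this work we answer these questions for generic weakly nonlinear systems. The effective equations of \cite{K13} do not give their inviscid limit. The limit is selected by equipartition of energy.

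More precisely, let $v\in\C^n\simeq\R^{2n}$ and let $H$ be a smooth Hamiltonian,
$$
H=H_2+O(|v|^3),\qquad H_2=\sum_{j=1}^n\la_jI_j,\qquad I_j=\tfrac12|v_j|^2,\quad\la_j>0 .
$$
Oscillations of amplitude $\e$ are described by $H_\e(v)=\e^{-2}H(\e v)$. In the slow time $\tau=\nu t$ the damped/driven system reads
\begin{equation}\label{eq}
dv_j+i\nu^{-1}\nabla_jH_\e(v)\,d\tau=-\gamma_jv_j\,d\tau+b_j\,d\beta_j,\qquad 1\le j\le n .
\end{equation}
Here $\gamma_j,b_j>0$, $\nabla_j$ is the real gradient in $v_j$, and the real and imaginary parts of the $\beta_j$ are independent standard Wiener processes. To confine the solutions we assume that for some $c,C>0$
\begin{equation}\label{conf}
|d^2H|\le C,\qquad H\ge c|v|^2,\qquad \sum\gamma_jv_j\cdot\nabla_jH\ge c|v|^2 .
\end{equation}
This holds if the second derivatives of $H-H_2$ are small. Then \eqref{eq} has a unique stationary measure $\mu^{\nu,\e}$. If $\e\to0$ before $\nu\to0$, it converges to the Gaussian measure
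\begin{equation}\label{gauss}
{\rm const}\cdot\exp\Big(-\sum\la_jI_j/T_j\Big)dv,\qquad T_j=\frac{\la_jb_j^2}{2\gamma_j}.
\end{equation}
The inviscid limit is the opposite order of limits, and it raises two questions.
\medskip

\noindent Q1. What happens to $\mu^{\nu,\e}$ when $\nu\to0$ and $\e$ is small but fixed?
\smallskip

\noindent Q2. Which effective equation governs the solutions in this limit?
\medskip

For small $\e$ most of the phase space is filled by KAM tori, on which the actions $I_j$ are almost constant for all time. One may therefore expect the answer \eqref{gauss} again. This is wrong. Put
$$
\bar\gamma=\frac1n\sum\gamma_j,\qquad\bar\sigma=\frac1n\sum\la_jb_j^2,\qquad
T=\frac{\bar\sigma}{2\bar\gamma}=\frac{\sum\gamma_jT_j}{\sum\gamma_j},
$$
and consider the scalar equation
\begin{equation}\label{eff}
dE=(n\bar\sigma-2\bar\gamma E)\,d\tau+\sqrt{2\bar\sigma E}\,d\beta ,
\end{equation}
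where $\beta$ is a standard real Wiener process. Let $\B$ be the open unit ball, and let $\cX_\la$ be the set of all $H\in C^\infty(\bar\B)$ of the form $H_2+O(|v|^3)$.

\begin{theorem}\label{tA}
Let $n\ge3$, and let $\sum s_j\la_j\ne0$ for all $s\in\Z^n$ with $0<\sum|s_j|\le4$. There is a residual set $\cG\subset\cX_\la$ with the following property. If $H$ satisfies \eqref{conf} and its restriction to $\bar\B$ belongs to $\cG$, then
\begin{equation}\label{gibbs}
\lim_{\e\to0}\,\limsup_{\nu\to0}\big\|\mu^{\nu,\e}-{\rm const}\cdot e^{-H_2/T}dv\big\|_{var}=0 .
\end{equation}
Moreover, for the solution of \eqref{eq} with $v(0)=v_0$ and any $f\in C_c(0,\infty)$,
\begin{equation}\label{aver}
\lim_{\e\to0}\,\limsup_{\nu\to0}\Big\|\int f(\tau)\big({\cal D}v(\tau)-m_\tau\big)d\tau\Big\|_{var}=0 .
\end{equation}
Here $m_\tau$ is the measure whose density is a function of $H_2$, and under which $H_2$ is distributed as the solution $E(\tau)$ of \eqref{eff} with $E(0)=H_2(v_0)$. The set $\cG$ does not depend on $\gamma_j$ and $b_j$.
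\end{theorem}

The noise enters the proof mainly through one fact: densities of inviscid limits are first integrals of class $W^{1,2}$. The rest is a deterministic theorem, in which the nonlinearity need not be small. Denote by $\cK(H)$ the union of all KAM tori of $H$ in $\B$ (see Section~\ref{sKAM}).

\begin{theorem}\label{tB}
Let $n\ge3$, and let $\cX$ be $C^\infty(\bar\B)$ or $\cX_\la$. For $H$ in a residual subset of $\cX$, every $F\in W^{1,2}(\B)$ with $\{H,F\}=0$ satisfies
$$
dF\wedge dH=0\qquad\text{almost everywhere on }\cK(H).
$$
\end{theorem}

Bounded measurable integrals which distinguish the tori are abundant, so the Sobolev regularity is essential. The mechanism is as follows. Resonant hypersurfaces have zero volume, but a $W^{1,2}$ function has traces on them. An Arnold-type drift along a resonance, however slow, forces the trace of an integral to be nearly constant on energy levels. Resonances are dense and cross each other, and traces depend continuously on the hypersurface. So the integral is nearly constant on the tori between them as well. For $n=2$ there is no room for such a drift.

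The same mechanism works for PDEs, where spare modes take the place of KAM tori. As in \cite{K13}, let $A=-\Delta+V(x)$ on a torus, with smooth $V\ge1$, and let $1\le\la_1\le\la_2\le\dots$ be its eigenvalues. We identify a function $u$ with the vector $v$ of its coefficients in the eigenbasis $\{e_j\}$, and denote by $h^r$ the space with the norm $|v|_r^2=\sum\la_j^r|v_j|^2$. Consider the equation
\begin{equation}\label{nls}
\dot u+i\big(Au+\nabla P(u)\big)=-\nu Au+\sqrt\nu\sum_{j\ge1}b_j\dot\beta_je_j,
\end{equation}
where all $b_j>0$ and $B_1=\sum\la_jb_j^2<\infty$. The nonlinearity $P$ belongs to a Fr\'echet space $\cP$ of the kind described in Section~\ref{sPDE}. This space can be chosen so that $\nabla P$ is infinitely smoothing. Let $\cP_0\subset\cP$ be the open set where $\sup\|d^2P\|_{h^0\to h^0}<1/2$.

\begin{theorem}\label{tC}
For every $P$ in a residual subset of $\cP_0$ there is a sequence $\nu_i\to0$ such that any stationary measures $\mu^{\nu_i}$ of \eqref{nls} satisfy
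$$
\int|v|_1^2\,d\mu^{\nu_i}\to0,\qquad\int|v|_2^2\,d\mu^{\nu_i}\ge B_1/3 .
$$
\end{theorem}

Thus the energy of the stationary state vanishes, while its dissipation, divided by $\nu$, does not. All injected energy is dissipated at wave numbers which go to infinity, and by interpolation $\int|v|_r^2d\mu^{\nu_i}\to\infty$ for $r>2$. In the regime of \cite{K13}, where the Hamiltonian term carries a factor $\nu$, there is no cascade.
\medskip

\noindent{\bf Earlier work.} Averaging for damped/driven Hamiltonian systems is understood when the unperturbed system is linear or integrable \cite{KP08,K13,HKM15,HKP}, and when it has one degree of freedom \cite{FW}. Heuristically, the limit should be a diffusion on the space of ergodic components, see \cite[Section~2.1]{GSV15}. By Theorem~\ref{tB}, generically the noise does not distinguish the ergodic components formed by KAM tori. Sznitman and Widmayer \cite{SW26} obtain a closed diffusion for the energy and enstrophy of a Galerkin model by adding a random stirring, which makes the fast motion ergodic. Here nothing is added, and the fast motion is not ergodic \cite{MM74}. We know of no earlier identification of the inviscid limit for a generic class of systems with $n\ge3$.

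Theorem~\ref{tB} is a Sobolev counterpart of Poincar\'e's theorem on the absence of analytic integrals, and of Fermi's attempt \cite{Fe23} to deduce ergodicity from it. Several ideas which we use are due to others. The role of $W^{1,2}$ integrals in fast advection is known from \cite{BHN05,CKRZ08}, and the interplay of external noise with resonances is discussed in \cite{Ch79}. Drift along a resonance goes back to Arnold \cite{Ar64}; the map which we build in Section~\ref{sCh} is a scattering map in the sense of \cite{DLS08}. Making a system integrable near a Diophantine torus by a flat perturbation is a device used by Douady \cite{Do88}. Our Baire argument is that of Fort \cite{Fo51}. Results on generic Arnold diffusion, such as \cite{GK14,KZ20}, produce special orbits and say nothing about stationary measures; we do not use them.

The theorems have clear limits. Genericity is meant in the sense of Baire, and the perturbations are compactly supported. So we do not cover analytic Hamiltonians, local nonlinearities or any prescribed system, and we get no rate in $\nu$. Theorem~\ref{tC} holds only along a sequence. The question of \cite{K13} remains open for the Euler equation itself.
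\medskip

\noindent{\it Agreements.} A set is residual if it contains a countable intersection of open dense sets. ``Arbitrarily small'' refers to the $C^\infty$ topology.

\noindent{\it Notations.} We write $\|\cdot\|$ and $\|\cdot\|_1$ for the norms in $L^2$ and $W^{1,2}$, ${\cal D}\xi$ for the law of $\xi$, and $X_H$ for the Hamiltonian vector field of $H$. The Ornstein--Uhlenbeck part of the generator of \eqref{eq} is
$\cM=\sum_j\big(\tfrac12b_j^2\Delta_j-\gamma_jv_j\cdot\nabla_j\big)$.

\section{Preliminaries}
\subsection{Apriori estimates.}
Conditions \eqref{conf} are invariant under the scaling $H\mapsto H_\e$. The drift in \eqref{eq} is Lipschitz and the noise is non-degenerate, so $v(\tau)$ has a density $\rho_\tau$ for $\tau>0$.

\begin{lemma}\label{lAp}
Uniformly in $\nu$ and $\e$,
$$
\E|v(\tau)|^4\le C\big(1+\E|v(0)|^4\big),\qquad
\|\rho_\tau\|^2+\int_\tau^{\tau+1}\|\nabla\rho_s\|^2ds\le C_1(1+\tau^{-n}),
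$$
where $C_1$ depends only on $n$, $\gamma_j$, $b_j$. There is a unique stationary measure. Its density satisfies $\int|v|^4\rho\,dv\le C$ and $\|\rho\|_1^2\le2C_1$.
\end{lemma}

\noindent{\it Proof.} By \eqref{conf}, $\cM H_\e^2\le-cH_\e^2+C$. Since $X_{H_\e}H_\e^2=0$, Ito's formula gives the moment bounds, and with non-degeneracy of the noise it gives the unique stationary measure. As $X_{H_\e}$ is divergence free, for a smooth compactly supported initial density we have
$$
\frac d{d\tau}\|\rho_\tau\|^2=-\sum b_j^2\|\nabla_j\rho_\tau\|^2+2\sum\gamma_j\,\|\rho_\tau\|^2 .
$$
The Nash inequality $\|\rho\|^{2+2/n}\le C\|\nabla\rho\|^2$ for probability densities on $\R^{2n}$ now yields the second estimate. It does not depend on the initial density, so by approximation it holds for any initial law, including the stationary one. \qed
\medskip

Densities with bounded $W^{1,2}$ norms and bounded moments form a precompact set in $L^1$. We will use this repeatedly.

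\subsection{Sobolev integrals.}
For a Hamiltonian $H$ on a domain $\cO$ let
$$
\cV(H)=\{G\in W^{1,2}(\cO):\ X_HG=0\}.
$$
We need two elementary properties.
\smallskip

(S1) If $H_i\to H$ in $C^1$, $G_i\in\cV(H_i)$ and $G_i\to G$ weakly in $W^{1,2}$, then $G\in\cV(H)$.
\smallskip

(S2) A function $G\in\cV(H)$ is preserved by the flow, as long as the orbits stay in $\cO$. So if a time-$t$ map sends a piece of a hypersurface onto a piece of a hypersurface, it carries the trace of $G$ on one to its trace on the other.
\smallskip

Traces on a hypersurface belong to $W^{1/2,2}_{loc}$. In a smooth family of hypersurfaces they vary continuously in $L^2_{loc}$.

\subsection{KAM tori.}\label{sKAM}
A {\it KAM torus} is the image $\cT$ of a smooth embedding $u:\T^n\to\B$ such that the flow of $H$ acts by $u(\vp)\mapsto u(\vp+t\omega)$, where $\omega$ is Diophantine. We write $\cT\in{\mathfrak T}_M$ if
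\begin{equation}\label{TM}
M^{-1}|\xi|\le|du\,\xi|\le M|\xi|\quad\forall\,\xi,\qquad |k\cdot\omega|\ge M^{-1}|k|^{-M}\quad\forall\,k\in\Z^n\setminus0 .
\end{equation}
Every KAM torus belongs to some ${\mathfrak T}_M$. It is Lagrangian, since the pull-back of the symplectic form is constant and exact. We use two classical results.
\smallskip

(K1) (Birkhoff normal form at a Diophantine torus, see \cite{AKN,Do88}.) For every $N$ there are symplectic coordinates $(I,\vp)$ near $\cT$, in which $u(\vp)=(0,\vp)$ and $H=K(I)+O(|I|^N)$.
\smallskip

(K2) (KAM theorem at an elliptic equilibrium, see \cite{Po82,AKN}.) Let $H\in\cX_\la$, where $\la$ has no resonances of order $\le4$. If the matrix of the quartic terms $I_jI_l$ in the Birkhoff normal form at $0$ is invertible, then $\cK(H)$ contains a set of Lebesgue density one at $0$.
\smallskip

The invertibility in (K2) is an open and dense condition in $\cX_\la$, because adding $s\sum I_j^2$ to $H$ shifts the matrix by a multiple of the identity.

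\section{Destruction of integrals along resonances.}
\subsection{The statement.}
Let $\cO=\cZ\times D\times\T^d$, where $d\ge3$ and $D\subset\R^d$ is open and bounded. Let $\cZ$ be a point, or a bounded sublevel set $\{H_0<E_0\}$ of a smooth proper function $H_0$ on some $\R^{2m}$. Consider
\begin{equation}\label{prod}
H=H_0(z)+K(I),\qquad(z,I,\vp)\in\cO,\qquad\omega=\nabla K .
\end{equation}
No assumption is made on the dynamics of $H_0$. We assume that everywhere in $D$
\begin{equation}\label{nondeg}
\omega\ne0,\quad\text{and the form }d^2K\text{ is non-degenerate on }\R^d\text{ and on }\omega^\perp .
\end{equation}

\begin{proposition}\label{pMain}
There is a sequence $Q_i\in C_c^\infty(\cO)$, tending to zero uniformly with all derivatives, with the following property. If $G_i\in\cV(H+Q_i)$ is bounded in $W^{1,2}(\cO)$, then every weak limit point $G$ of it satisfies $dG\wedge dH=0$.
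\end{proposition}

We first observe that
\begin{equation}\label{noangle}
\text{functions }G\in\cV(H)\text{ do not depend on }\vp .
\end{equation}
Indeed, let $G_l(z,I)$, $l\ne0$, be a Fourier coefficient of $G$ in $\vp$. Then $X_{H_0}G_l=-i(l\cdot\omega(I))G_l$. The flow of $H_0$ has at most countably many eigenvalues in $L^2(\cZ)$, and by \eqref{nondeg} the function $l\cdot\omega$ takes each value on a null set. So $G_l=0$.

\subsection{Test functionals.}
For a primitive $k\in\Z^d$ let $\cR_k=\{I\in D:k\cdot\omega(I)=0\}$. By \eqref{nondeg} these are smooth hypersurfaces, and they intersect pairwise transversally. Call a point of $\cR_k$ {\it twisting} if $d^2K(k,k)\ne0$ there.

A unimodular change of angles and the dual change of actions give coordinates $(\tilde p,J;q,\psi)$ with $q=k\cdot\vp$ and $\partial_{\tilde p}K=k\cdot\omega$. Near a twisting point, $\cR_k$ is a graph $\tilde p=p_*(J)$. For $q$ in an interval of length less than $2\pi$ put
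$$
p=\tilde p-p_*(J),\qquad\Psi=\psi+q\nabla p_*(J),\qquad\zeta=(z,J,\Psi).
$$
The coordinates $(p,q,\zeta)$ are symplectic, and in them
\begin{equation}\label{chart}
H=K_0(\zeta)+p^2K_1(p,J),\qquad K_0=H_0(z)+K(p_*(J),J).
\end{equation}
Here $dK_0\ne0$, and $K_0$ commutes with $H$. The flow $\Phi^t$ of $K_0$ preserves $J$, $H_0$ and the volume $d\zeta$.

Near any point $\zeta$ take a flow box $\cU$ with Darboux coordinates $(t,K_0,y)$. Let $S$ be $K_0$ or one of the coordinates $y_i$. Then $\{S,K_0\}=0$, and the fields $X_S$ span the tangent spaces to the levels of $K_0$. For $\phi\in C_c^\infty(\cU)$ and a segment $\Delta$ define the {\it test functional}
\begin{equation}\label{test}
L(G)=\frac1{|\Delta|}\int_\Delta\int G(0,q,\zeta)\,X_S\phi(\zeta)\,d\zeta\,dq .
\end{equation}
It is continuous on $W^{1,2}(\cO)$. By \eqref{noangle}, its restriction to $\cV(H)$ does not depend on $\Delta$.

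\begin{lemma}\label{lSpan}
If $G\in\cV(H)$ is annihilated by all test functionals, then $dG\wedge dH=0$.
\end{lemma}

\noindent{\it Proof.} By \eqref{noangle}, $G=G(z,I)$. The assumption says that near twisting points the trace of $G$ on $\cZ\times\cR_k$ has zero distributional derivatives along the levels of $H$.

Fix $I_0\in D$. Since $\dim\omega^\perp\ge2$, there are independent vectors $k^1,k^2\in\omega(I_0)^\perp$ with $d^2K(k^i,k^i)\ne0$. By \eqref{nondeg}, the vectors $\omega$, $d^2K\,k^1$, $d^2K\,k^2$ are independent at $I_0$. Choose $k^0\in\Q^d$ with $k^0\cdot\omega(I_0)\ne0$, choose $\tilde k^i\in\Q^d$ close to $k^i$, and put
$$
\sigma_i=\frac{\tilde k^i\cdot\omega}{k^0\cdot\omega},\qquad\text{so that}\qquad
\nabla\sigma_i=\frac{d^2K\,(\tilde k^i-\sigma_ik^0)}{k^0\cdot\omega}.
$$
For $I$ near $I_0$ the differentials $dH,d\sigma_1,d\sigma_2$ are independent. A level $\{\sigma_i=c\}$ with rational $c$ lies in the resonance with the vector $\tilde k^i-ck^0$. This vector is close to $k^i$, so the level consists of twisting points.

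Take local coordinates $(H,\sigma_i,x)$ in the $(z,I)$-space. The traces of $G$ on the rational levels of $\sigma_i$ do not depend on $x$. By continuity of traces this holds on all levels. So $dG$ lies in the span of $dH$ and $d\sigma_i$, both for $i=1$ and for $i=2$. \qed

\subsection{A resonant channel.}\label{sCh}
The next lemma is the core of the paper. We turn a piece of the resonance into a separatrix, and add a kick which shifts $\zeta$ along it.

\begin{lemma}\label{lCh}
Let $L$ be as in \eqref{test} and $\eta>0$. Let $\cO'$ be the part of $\cO$ where $p$ is close to $0$, $q$ is close to $\Delta$, and $J$ is close to the $J$-projection of $\supp\phi$, with any prescribed degree of closeness. There are arbitrarily small $Q\in C_c^\infty(\cO')$ such that $|L(G)|\le\eta\|G\|_1$ for every $G\in W^{1,2}(\cO)$ which is an integral of $H+Q$ in $\cO'$.
\end{lemma}

\noindent{\it Proof.} Let $\Delta=[q_-,q_+]$, with the midpoint $q_0$. Take $\tilde S\in C_c^\infty(\cU)$, supported close to $\supp\phi$ and equal to $S$ near it. Take a relatively compact set
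$$
\cY=\{\zeta:\ H_0(z)<E,\ J\in D_0\}\supset\supp\tilde S,
$$
where $D_0$ is a small neighbourhood of the $J$-projection of $\supp\tilde S$. It is $\Phi^t$-invariant. Let $\chi(p,\zeta)$ be a cut-off function, equal to one near $\{0\}\times\bar\cY$. Let $w(q)$ be a smooth function, supported close to $\Delta$ and positive inside $\Delta$, such that
$$
w=q-q_-\ \text{ near }q_-,\qquad w=1\ \text{ near }q_0,\qquad w=q_+-q\ \text{ near }q_+ .
$$
We put
$$
Q=\chi(p,\zeta)\big(a\,p\,w(q)+\kappa\,\theta(q)\tilde S(\zeta)\big),\qquad
\theta\in C_c^\infty(q_0-\delta,q_0+\delta),\quad\int\theta=a .
$$
The small positive numbers $a,\delta,\kappa$ are chosen in this order. In particular, $t_0=4\delta/a$ is as small as we need. Outside the support of $\theta\tilde S$ the hypersurface $\Sigma=\{p=0,\ \zeta\in\cY\}$ is invariant, and by \eqref{chart} the motion on it is
\begin{equation}\label{onS}
\dot q=a\,w(q),\qquad\dot\zeta=X_{K_0}(\zeta).
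\end{equation}

{\it Step 1. The trace away from the kick.} Put $g_x=G(0,q_-+x,\cdot)\in L^2(\cY)$. By the trace theorem,
$$
{\cal I}(r)=\int_0^r\!\!\int_0^r\frac{\|g_x-g_{x'}\|^2}{|x-x'|^2}\,dx\,dx'<\infty,
$$
so ${\cal I}(r)\to0$ as $r\to0$. By \eqref{onS} and (S2), for small $x>0$ and $t\le0$ we have $g_{e^{at}x}\circ\Phi^t=g_x$. As $\Phi^t$ preserves the volume, ${\cal I}(e^{at}r)={\cal I}(r)$ for small $r$. Hence ${\cal I}(r)=0$. So $g_x$ does not depend on $x$, and it is $\Phi^t$-invariant. Transporting it by \eqref{onS}, and arguing in the same way at $q_+$, we find $\Phi^t$-invariant functions $g_\pm$ on $\cY$ such that
$$
G(0,q,\cdot)=g_-\ \text{ for }q_-<q<q_0-\delta,\qquad
G(0,q,\cdot)=g_+\ \text{ for }q_0+\delta<q<q_+ .
$$

{\it Step 2. The two sides agree.} Consider the open set of $\zeta\in\cY$ for which $\Phi^t\zeta\notin\supp\tilde S$ when $0\le t\le t_0$. For such $\zeta$ and $q\in(q_0-2\delta,q_0-\delta)$, the orbit of $(0,q,\zeta)$ passes the kick by the equations \eqref{onS}. So $g_-=g_+\circ\Phi^{t_0}=g_+$ on this set. Since $\supp\tilde S$ is compact in a flow box and $t_0$ is small, the set meets every orbit of $\Phi^t$. By invariance, $g_-=g_+=:g$ a.e. in $\cY$. Clearly $\|g\|\le C\|G\|_1$, where $C$ does not depend on $a,\delta,\kappa$.

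{\it Step 3. The kick.} Now let $\zeta$ be near $\supp\phi$, with $q$ as in Step~2. During the time $t_0$ the orbit of $(0,q,\zeta)$ stays in the region where
$$
H+Q=K_0(\zeta)+p^2K_1(p,J)+ap+\kappa\,\theta(q)S(\zeta).
$$
Along it $p=O(\kappa)$ and $q(t)=q+at+O(\kappa)$. Both $H+Q$ and $K_0$ are conserved, since $\{S,K_0\}=0$. At the times $0$ and $t_0$ we have $\theta=0$. So $p\,(a+pK_1)=0$ at time $t_0$, and for small $\kappa$ {\it the orbit returns exactly to} $\Sigma$.

Next, $\dot\zeta=X_{K_0}+\kappa\theta(q(t))X_S+O(\kappa^2)$. The two vector fields commute, and $\int_0^{t_0}\theta(q(t))\,dt=1+O(\kappa)$. Therefore
$$
\zeta(t_0)=\Phi^{t_0}\big(\Theta_q(\zeta)\big),\qquad\Theta_q={\rm id}+\kappa X_S+O(\kappa^2)\quad\text{in }C^1,
$$
uniformly in $q$. By (S2) and Steps 1 and 2, for a.e. $q$ we have $g\circ\Theta_q=g$ near $\supp\phi$. Multiply this equality by $\phi$, integrate and change the variable in the left-hand side. Since $X_S$ is divergence free, after division by $\kappa$ we get
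$$
\Big|\int g\,X_S\phi\,d\zeta\Big|\le C(a,\delta)\,\kappa\,\|g\| .
$$
The interval $|q-q_0|\le\delta$ contributes at most $C\sqrt\delta\,\|G\|_1$ to \eqref{test}. So $|L(G)|\le\big(C\sqrt\delta+C(a,\delta)\kappa\big)\|G\|_1$, and the lemma follows. \qed

\subsection{Proof of Proposition \ref{pMain}.}
For a continuous linear functional $L$ on $W^{1,2}(\cO)$ put
$$
|L|_Q=\sup\{|L(G)|:\ G\in\cV(H+Q),\ \|G\|_1\le1\}.
$$
This is a seminorm, bounded by the norm of $L$. By (S1) and weak compactness,
\begin{equation}\label{null}
\text{if }L\text{ vanishes on }\cV(H),\text{ then }|L|_Q\to0\text{ as }Q\to0 .
\end{equation}

We claim that for any test functionals $L_1,\dots,L_m$ there are arbitrarily small $Q$ for which all $|L_j|_Q$ are arbitrarily small. This follows from Lemma~\ref{lCh}, by adding up the perturbations, if the sets $\cO'$ can be made disjoint. We achieve this in two steps.

For functionals with the same resonance we replace the segments $\Delta$ by disjoint ones. This changes each $L_j$ by a functional which vanishes on $\cV(H)$, so it is harmless by \eqref{null}.

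For different resonances we use their transversality. The other resonances cut the given one along finitely many hypersurfaces in the $J$-space. A hypersurface has zero $W^{1/2,2}$ capacity. So there are smooth functions $\chi_l(J)$, vanishing near these hypersurfaces, such that $\chi_l\phi\to\phi$ in $W^{1/2,2}$. Then $X_S(\chi_l\phi)\to X_S\phi$ in $W^{-1/2,2}$. By the trace theorem, replacing $\phi$ by $\chi_l\phi$ changes $L_j$ by a functional of arbitrarily small norm. After this replacement the supports which belong to different resonances have disjoint projections to $D$. The claim is proved.

Let $\cV_0=\{G\in\cV(H):dG\wedge dH=0\}$. By Lemma~\ref{lSpan} and the Hahn--Banach theorem, each functional vanishing on $\cV_0$ lies in the closed span of the test functionals and of the functionals vanishing on $\cV(H)$. Take a dense sequence $L^1,L^2,\dots$ in the annihilator of $\cV_0$. By the claim and \eqref{null}, there are $Q_i\to0$ with $|L^j|_{Q_i}\le1/i$ for all $j\le i$. Any weak limit point of a bounded sequence $G_i\in\cV(H+Q_i)$ is annihilated by all $L^j$. So it belongs to $\cV_0$. \qed

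\section{Integrals of a generic Hamiltonian.}
In this section we prove Theorem~\ref{tB}, and $\cV(H)\subset W^{1,2}(\B)$.

\subsection{Generic integrals are robust.}
\begin{lemma}\label{lRob}
There is a residual set $\cG_0\subset\cX$ with the following property. If $H\in\cG_0$, $F\in\cV(H)$ and $\eta>0$, then every $H'\in\cX$ close enough to $H$ has an integral $G\in\cV(H')$ with $\|G-F\|_1\le\eta$.
\end{lemma}

\noindent{\it Proof.} Consider the closed balls ${\cal B}\subset W^{1,2}(\B)$ with rational radii and with centres in a countable dense set. By (S1), each set $\cX_{\cal B}=\{H:\cV(H)\cap{\cal B}\ne\emptyset\}$ is closed. So its boundary is nowhere dense. Let $\cG_0$ be the complement of the union of these boundaries. If $H\in\cG_0$ and ${\cal B}\ni F$ has diameter at most $\eta$, then $H$ belongs to $\cX_{\cal B}$, hence to its interior. \qed

\subsection{A covering by tubes.}
Fix $M$ and $N>n+M+1$. Let ${\mathfrak T}_{M,M'}$ consist of those $\cT\in{\mathfrak T}_M$ for which the chart in (K1) can be chosen as follows. It covers the $1/M'$-neighbourhood of $\cT$, this neighbourhood contains no critical points of $H$ and lies in $\B$, and the chart, its inverse and $K$ have $C^{N+1}$-norms at most $M'$. These families increase with $M'$ and exhaust ${\mathfrak T}_M$. We fix such a chart for each torus. The tube $U_r(\cT)=\{|I|<r\}$ has the volume $c_nr^n$.

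\begin{lemma}\label{lCov}
For all small $r$, the tori from ${\mathfrak T}_{M,M'}$ are covered by finitely many tubes $U_r(\cT_i)$, $\cT_i\in{\mathfrak T}_{M,M'}$. These tubes split into at most $C_M$ classes, in each of which the tubes $U_{2r}(\cT_i)$ are disjoint. The number $C_M$ depends only on $M$ and $n$.
\end{lemma}

\noindent{\it Proof.} On $\cT$ the form $dI_j$ is, up to a sign, the contraction of the symplectic form with $\partial u/\partial\vp_j$. So by \eqref{TM}, close to $\cT$ the quantity $|I|$ is comparable with the distance to $\cT$, with constants depending only on $M$. We show that for some $C=C(M)$ and all small $s$,
\begin{equation}\label{engulf}
U_s(\cT)\cap U_s(\cT')\ne\emptyset\quad\Longrightarrow\quad U_s(\cT')\subset U_{Cs}(\cT).
\end{equation}
Under the assumption, $\cT'$ has a point with $|I|\le C's$ in the chart of $\cT$. Since $\dot I=O(|I|^N)$, its orbit satisfies $|I|\le2C's$ during a time $c(M')s^{1-N}$. On the other hand, this orbit becomes $Ms$-dense in $\cT'$ within a time $C''s^{-n-M}$. Indeed, take a bump function of mean one, supported in an $s$-ball of $\T^n$. By its Fourier expansion and \eqref{TM}, its average over an orbit segment of duration $t$ is $1+O(t^{-1}s^{-n-M})$, and so it is positive for $t\ge C''s^{-n-M}$. As $N>n+M+1$, the second time is the shorter one, and \eqref{engulf} follows.

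Put $s=r/C$ and take a maximal family of tori $\cT_i$ with disjoint tubes $U_s(\cT_i)$. By \eqref{engulf}, the tubes $U_r(\cT_i)$ cover all the tori. If $U_{2r}(\cT_j)$ meets $U_{2r}(\cT_i)$, then $U_s(\cT_j)\subset U_{2Cr}(\cT_i)$. Comparing volumes, we see that for a given $i$ there are at most $(2C^2)^n$ such $j$. So this number of classes suffices. \qed

\subsection{Proof of Theorem \ref{tB}.}
Let $H\in\cG_0$ and $F\in\cV(H)$. Fix $M$ and $\eta\in(0,1)$. The neighbourhood of $H$ given by Lemma~\ref{lRob} contains an open ball in some $C^m$-norm, $m\ge1$, and we may assume that its radius is at most $\eta$. Choose $N>\max(m,\,n+M+1)$, any $M'$, and one class of tubes from Lemma~\ref{lCov}.

Let $\chi$ be a cut-off function, equal to one on the unit ball and supported in $\{|I|<2\}$. In each tube $U_{2r}(\cT_i)$ of the class replace $H$ by
$$
H'=H+\chi(I/r)\big(K(I)+s|I|^2-H\big),
$$
and put $H'=H$ elsewhere. The tubes are disjoint and avoid the critical points of $H$. So $H'\in\cX$ and
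$$
|H'-H|_{C^m}\le C(M')\big(r^{N-m}+|s|r^{2-m}\big).
$$
We take $r$ and then $s$ so small that $H'$ lies in the ball above.

In $U_r(\cT_i)$ we have $H'=K+s|I|^2$. The Hessian determinant of this function, and the determinant of the Hessian bordered by the gradient, are polynomials in $s$. Their leading terms are $(2s)^n$ and $-(2s)^{n+1}|I|^2$. By Fubini's theorem, for a.e. $s$ both are non-zero for a.e. $I$. For such $s$ condition \eqref{nondeg} holds on an open set $D_i\subset\{|I|<r\}$ of full measure.

Apply Proposition~\ref{pMain} in each $D_i\times\T^n$, with $\cZ$ a point, and add up the perturbations. We get Hamiltonians which converge to $H'$, so by Lemma~\ref{lRob} they eventually have integrals within the distance $\eta$ from $F$. A weak limit point $G$ of these integrals satisfies $\|G-F\|_1\le\eta$, and $dG\wedge dH'=0$ a.e. in the union $U$ of the tubes $U_r(\cT_i)$ of the class. Therefore
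$$
\|dF\wedge dH\|_{L^2(U)}\le\|dF\wedge d(H-H')\|+\|d(F-G)\wedge dH'\|\le C(F,H)\,\eta .
$$
Summing over the classes, we see that the union of the tori from ${\mathfrak T}_{M,M'}$ has outer measure at most $C_MC(F,H)^2\eta^2$ with respect to the measure $|dF\wedge dH|^2dv$. Outer measure is continuous along increasing sequences, so the same bound holds for ${\mathfrak T}_M$. It remains to let $\eta\to0$ and to take the union over $M$. \qed

\section{Averaging and stationary solutions.}
We now prove Theorem~\ref{tA}. Let $\cG$ be the set of those $H\in\cG_0\subset\cX_\la$ to which (K2) applies. It is residual. Let $\rho^{\nu,\e}_\tau$ be the density of a stationary solution of \eqref{eq}, or of the solution with $v(0)=v_0$.

By Lemma~\ref{lAp} these densities are bounded in $L^2_{loc}((0,\infty);W^{1,2})$ and have bounded moments. Let $\rho^\e$ be any weak limit point as $\nu\to0$, and let $\rho$ be any weak limit point of such $\rho^\e$ as $\e\to0$. The integrals $\int f(\tau)\rho^{\nu,\e}_\tau d\tau$ form a precompact set in $L^1$. So to prove \eqref{gibbs} and \eqref{aver} it suffices to identify $\rho$.

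\subsection{The limit is microcanonical.}
Multiplying the Fokker--Planck equation for \eqref{eq} by $\nu$ and letting $\nu\to0$, we find that $X_{H_\e}\rho^\e_\tau=0$ for a.e. $\tau$. So $\rho^\e_\tau(\cdot/\e)\in\cV(H)$. By Theorem~\ref{tB},
$$
d\rho^\e_\tau\wedge dH_\e=0\qquad\text{a.e. on }\ \e^{-1}\cK(H).
$$
Therefore, for any ball $\B'$,
$$
\int_{\B'}|d\rho^\e_\tau\wedge dH_\e|\,dv\le C(\B')\,\|\rho^\e_\tau\|_1\,\big|\B'\setminus\e^{-1}\cK(H)\big|^{1/2}.
$$
By (K2) the last factor tends to zero with $\e$. Since $H_\e\to H_2$ in $C^\infty_{loc}$, we get $d\rho_\tau\wedge dH_2=0$. The levels of $H_2$ are connected, so $\rho_\tau$ is a function of $H_2$ for a.e. $\tau$.

\subsection{The effective equation.}
For $s>0$ the function $e^{-sH_\e}$ is an integral of the fast motion. By Ito's formula,
$$
\E\,e^{-sH_\e(v(\tau))}=\E\,e^{-sH_\e(v(0))}+\int_0^\tau\E\,(\cM e^{-sH_\e})(v(\tau'))\,d\tau' .
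$$
The functions under the expectations decay like Gaussians, uniformly in $\e$. So this identity survives both limits, for a.e. $\tau$. We have
$$
\cM e^{-sH_2}=\sum_j\Big(-s\la_jb_j^2+\big(2\gamma_js+\la_jb_j^2s^2\big)\la_jI_j\Big)e^{-sH_2}.
$$
The microcanonical mean of $\la_jI_j$ on the level $\{H_2=E\}$ is $E/n$ for each $j$. So the Laplace transform $\Lambda(\tau,s)=\int e^{-sH_2}\rho_\tau\,dv$ satisfies
\begin{equation}\label{Lap}
\partial_\tau\Lambda=-n\bar\sigma s\,\Lambda-(2\bar\gamma s+\bar\sigma s^2)\,\partial_s\Lambda .
\end{equation}
This is also the equation for $\E e^{-sE(\tau)}$, where $E$ solves \eqref{eff}. Its backward characteristics stay in $\{s>0\}$, so $\Lambda$ is determined by $\Lambda(0,s)=e^{-sH_2(v_0)}$. Thus $\rho_\tau dv=m_\tau$ for a.e. $\tau$, and \eqref{aver} follows.

In the stationary case \eqref{Lap} and $\Lambda(0+)=1$ give $\Lambda=(1+Ts)^{-n}$. This is the Laplace transform of the law of $H_2$ under the Gibbs measure with the temperature $T$. So \eqref{gibbs} holds, and Theorem~\ref{tA} is proved. \qed

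\begin{example} (Energy transfer.)
The $j$-th mode receives energy from the noise at the rate $2\nu\gamma_jT_j$, and loses it to the damping at the rate $2\nu\gamma_j\E(\la_jI_j)$. For the measure \eqref{gauss} the two rates are equal, and the modes exchange no energy. By \eqref{gibbs}, in the inviscid limit the $j$-th mode passes energy to the others at the rate $2\nu\gamma_j\big(T_j-T+o(1)\big)$. To leading order this does not depend on the nonlinearity which carries out the transfer. Unless all $T_j$ are equal, the limits $\nu\to0$ and $\e\to0$ do not commute.
\end{example}

\section{The Schr\"odinger equation.}\label{sPDE}
Let ${\cal C}_n$ be the space of functions from $C_c^\infty(\C^n)$ which are $O(|v|^3)$ at the origin. We regard them as functions on $h^0$ which depend only on $v_1,\dots,v_n$. Let $\cP$ be any Fr\'echet space of $C^2$ functions on $h^0$, vanishing at $0$ with their gradients, such that:
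\smallskip

(a) the union of the spaces ${\cal C}_n$ is dense in $\cP$;

(b) $\sup\|d^2P\|_{h^0\to h^0}$ is a continuous norm on $\cP$;

(c) a sequence in ${\cal C}_n$ which has a common compact support and tends to zero in $C^\infty$ tends to zero in $\cP$.
\smallskip

\noindent For example, one may complete $\bigcup{\cal C}_n$ with respect to the suprema of all differentials, measured as multilinear forms on all spaces $h^{-r}$, $r\in{\mathbb N}$.

Let $P\in\cP_0$ and $H=\frac12|v|_1^2+P$. Then $\nabla P$ is globally Lipschitz in $h^0$, so \eqref{nls} is well posed there. We have $|\nabla P|_0\le\frac12|v|_0$, the function $H$ is strictly convex, and
$$
\langle\nabla H,v\rangle\ge\tfrac12|v|_1^2,\qquad
\tfrac12|v|_2^2\le\langle\nabla H,Av\rangle\le\tfrac32|v|_2^2,\qquad
\la_j\le\Delta_jH\le3\la_j .
$$
Ito's formula for $H$ and $H^2$ and the Bogolyubov--Krylov argument show that stationary measures exist, and that each of them satisfies
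\begin{equation}\label{bal}
\tfrac12B_1\le\int\langle\nabla H,Av\rangle\,d\mu\le\tfrac32B_1,\qquad\int|v|_1^4\,d\mu\le C .
\end{equation}
Hence $B_1/3\le\int|v|_2^2\,d\mu\le3B_1$. This is the second assertion of Theorem~\ref{tC}.

For $l\ge1$ let $\cG_l$ be the set of $P\in\cP_0$ for which there is $\nu<1/l$ such that all stationary measures satisfy $\int\min(1,|v|_1^2)\,d\mu<1/l$. In view of the fourth moment bound in \eqref{bal}, Theorem~\ref{tC} holds for all $P\in\bigcap\cG_l$. So it follows from the next lemma.

\begin{lemma}
Each set $\cG_l$ is open and dense in $\cP_0$.
\end{lemma}

\noindent{\it Proof.} Let $P_i\to P$ and let $\nu$ be fixed. By \eqref{bal} the stationary measures for $P_i$ are tight in $h^1$. On finite time intervals solutions depend continuously on the initial data and on $P$. So all limit points of these measures are stationary for $P$. This implies that $\cG_l$ is open.

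To prove density, take $P\in\cP_0\cap{\cal C}_{n_0}$ and a large $n\ge n_0+3$. We will perturb $P$ by elements of ${\cal C}_n$. For such nonlinearities the stationary measure is unique. It is the product of the stationary measure of a system \eqref{eq} on $\C^n$, with $\gamma_j=\la_j$ and $\e=1$, and of a Gaussian measure on the remaining modes. The latter contributes $\sum_{j>n}b_j^2$ to $\int|v|_1^2d\mu$. From now on $H$ denotes the Hamiltonian on $\C^n$.

Write $z=(v_1,\dots,v_{n-3})$, and let $(I,\vp)$ be the action-angle variables of the last three modes. They do not enter $P$, so $H=H_0(z)+\la'\cdot I$ with $\la'=(\la_{n-2},\la_{n-1},\la_n)$. Put
$$
\cO_R=\{H_0<R\}\times(R^{-1},R)^3\times\T^3,\qquad H^R=H+s_R|I|^2\chi_R .
$$
Here $\chi_R\in C_c^\infty(\C^n)$ equals one on $\cO_R$, and $s_R>0$ is so small that $H^R-H\to0$ in $\cP$ as $R\to\infty$. On $\cO_R$ the Hamiltonian $H^R$ has the form \eqref{prod} and satisfies \eqref{nondeg}. Let $Q_i$ be given by Proposition~\ref{pMain}. By (c), $Q_i\to0$ in $\cP$.

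We pass to limit points of the stationary densities for $H^R+Q_i$: first as $\nu\to0$, then as $i\to\infty$, and then as $R\to\infty$. By Lemma~\ref{lAp} all these limits can be taken weakly in $W^{1,2}$ and strongly in $L^1$. The first limit is an integral of $H^R+Q_i$. So the second limit $\rho^R$ satisfies $d\rho^R\wedge dH^R=0$ in $\cO_R$, and the third limit $\rho$ satisfies $d\rho\wedge dH=0$ a.e. in $\C^n$. As $H$ is convex, $\rho=g(H)$.

For a linear vector field $Y$, the coarea formula and the divergence theorem give
$$
\int\langle\nabla H,Y\rangle\,\rho\,dv=\vartheta\,{\rm div}\,Y,\qquad\vartheta=\int g(E)\,\big|\{H\le E\}\big|\,dE .
$$
For $Y=Av$, by \eqref{bal} and Fatou's lemma, we get $2\vartheta\sum_{j\le n}\la_j\le\frac32B_1$. For $Y=v$ we get $\frac12\int|v|_1^2\rho\,dv\le2n\vartheta$. So
$$
\int|v|_1^2\,\rho\,dv\le\frac{3B_1n}{\la_1+\dots+\la_n}.
$$
Since $\la_j\to\infty$, we can choose $n$ so that the right-hand side plus $\sum_{j>n}b_j^2$ is less than $1/(2l)$. For suitable large $R$ and $i$ and a suitable $\nu<1/l$, the stationary density for $H^R+Q_i$ is within $1/(2l)$ of $\rho$ in $L^1$. The corresponding nonlinearity belongs to $\cG_l$, and it is as close to $P$ as we wish. By (a), $\cG_l$ is dense. \qed

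\begin{thebibliography}{CKRZ08}

\bibitem[AKN06]{AKN} V.~I. Arnold, V.~V. Kozlov, and A.~I. Neishtadt, \emph{Mathematical Aspects of Classical and Celestial Mechanics}, 3rd ed., Springer, Berlin, 2006.

\bibitem[Arn64]{Ar64} V.~I. Arnold, \emph{Instability of dynamical systems with several degrees of freedom}, Soviet Math. Dokl. \textbf{5} (1964), 581--585.

\bibitem[BHN05]{BHN05} H.~Berestycki, F.~Hamel, and N.~Nadirashvili, \emph{Elliptic eigenvalue problems with large drift and applications to nonlinear propagation phenomena}, Comm. Math. Phys. \textbf{253} (2005), 451--480.

\bibitem[Chi79]{Ch79} B.~V. Chirikov, \emph{A universal instability of many-dimensional oscillator systems}, Phys. Rep. \textbf{52} (1979), 263--379.

\bibitem[CKRZ08]{CKRZ08} P.~Constantin, A.~Kiselev, L.~Ryzhik, and A.~Zlato\v{s}, \emph{Diffusion and mixing in fluid flow}, Ann. of Math. \textbf{168} (2008), 643--674.

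\bibitem[DLS08]{DLS08} A.~Delshams, R.~de~la Llave, and T.~M. Seara, \emph{Geometric properties of the scattering map of a normally hyperbolic invariant manifold}, Adv. Math. \textbf{217} (2008), 1096--1153.

\bibitem[Dou88]{Do88} R.~Douady, \emph{Stabilit\'e ou instabilit\'e des points fixes elliptiques}, Ann. Sci. \'Ec. Norm. Sup. \textbf{21} (1988), 1--46.

\bibitem[Fer23]{Fe23} E.~Fermi, \emph{Beweis, dass ein mechanisches Normalsystem im allgemeinen quasi-ergodisch ist}, Phys. Z. \textbf{24} (1923), 261--265.

\bibitem[For51]{Fo51} M.~K. Fort, \emph{Points of continuity of semi-continuous functions}, Publ. Math. Debrecen \textbf{2} (1951), 100--102.

\bibitem[FW12]{FW} M.~Freidlin and A.~Wentzell, \emph{Random Perturbations of Dynamical Systems}, 3rd ed., Springer, 2012.

\bibitem[GK14]{GK14} M.~Guardia and V.~Kaloshin, \emph{Orbits of nearly integrable systems accumulating to KAM tori}, preprint (2014).

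\bibitem[G\v{S}V15]{GSV15} N.~Glatt-Holtz, V.~\v{S}ver\'ak, and V.~Vicol, \emph{On inviscid limits for the stochastic Navier--Stokes equations and related models}, Arch. Ration. Mech. Anal. \textbf{217} (2015), 619--649.

\bibitem[HKM15]{HKM15} G.~Huang, S.~Kuksin, and A.~Maiocchi, \emph{Time-averaging for weakly nonlinear CGL equations with arbitrary potentials}, Fields Inst. Commun. \textbf{75} (2015), 323--349.

\bibitem[HKP23]{HKP} G.~Huang, S.~Kuksin, and A.~Piatnitski, \emph{Averaging for stochastic perturbations of integrable systems}, arXiv preprint (2023).

\bibitem[KP08]{KP08} S.~B. Kuksin and A.~L. Piatnitski, \emph{Khasminskii--Whitham averaging for randomly perturbed KdV equation}, J. Math. Pures Appl. \textbf{89} (2008), 400--428.

\bibitem[Kuk13]{K13} S.~B. Kuksin, \emph{Weakly nonlinear stochastic CGL equations}, Ann. Inst. H.~Poincar\'e Probab. Statist. \textbf{49} (2013), 1033--1056.

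\bibitem[KZ20]{KZ20} V.~Kaloshin and K.~Zhang, \emph{Arnold Diffusion for Smooth Systems of Two and a Half Degrees of Freedom}, Princeton University Press, 2020.

\bibitem[MM74]{MM74} L.~Markus and K.~R. Meyer, \emph{Generic Hamiltonian dynamical systems are neither integrable nor ergodic}, Mem. Amer. Math. Soc. \textbf{144} (1974).

\bibitem[P\"os82]{Po82} J.~P\"oschel, \emph{Integrability of Hamiltonian systems on Cantor sets}, Comm. Pure Appl. Math. \textbf{35} (1982), 653--696.

\bibitem[SW26]{SW26} A.-S. Sznitman and K.~Widmayer, \emph{An inviscid limit to an effective energy-enstrophy diffusion process}, arXiv:2602.15805 (2026).

\end{thebibliography}
\end{document}
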